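# Non-commutative finite flat group schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $O$ be a complete discrete valuation ring with perfect residue field $k$ of characteristic $p\ge 2$. We classify the generically étale finite flat group schemes over $O$, without assuming commutativity and without restricting the order. If $O$ has absolute ramification index $e$, it follows that the group schemes of period $p$ over $O$, of any nilpotency class, are equivalent to the group schemes of period $p$ over $k[[u]]$ whose conormal module is killed by $u^e$. We also obtain an integral form of Deligne's theory of close local fields, and we describe $p$-group schemes of class $<p$ by Lie algebras in Breuil–Kisin modules.

## 0. Introduction

Fix a prime $p$, possibly $2$, and a perfect field $k$ of characteristic $p$. Let $O$ be a complete discrete valuation ring with residue field $k$, uniformiser $\pi$ and fraction field $K$, of either characteristic. Write $\mathrm{Gr}_O$ for the category of finite flat group schemes over $O$ with étale generic fibre. Its objects need not be commutative and may have any order. If $\operatorname{char}K=0$, it contains every finite flat group scheme over $O$.

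For $G\in \mathrm{Gr}_O$, let $\omega_G$ be the conormal module of the unit section. We say that $G$ has period $p$ if $g^p=1$ for all its points.

### 0.1. Motivation

Suppose that $\operatorname{char}K=0$, and let $e$ be the absolute ramification index. For $p>2$, Abrashkin [Ab] gives a direct proof of Breuil's theorem [Br]: commutative finite flat group schemes of period $p$ over $O$ are antiequivalent to a category $\mathrm{MF}^e_S$ of filtered modules over $S=k[[u]]$.

Most hypotheses of this theorem are known to be removable. Kisin [Ki] treats any $p$-power period. Kim [Km], Lau [La] and Liu [Li] treat $p=2$. Prismatic Dieudonné theory [ALB], [Mo] has led to a classification over every $p$-adic base, due to Madapusi and Mondal [MM]. All these results concern commutative group schemes, and we know of no classification without that hypothesis. We remove it here.

One reading of the theorem does not mention modules. The category $\mathrm{MF}^e_S$ also describes the commutative group schemes $H$ of period $p$ over $S$ with $u^e\omega_H=0$. The resulting correspondence between the two characteristics is studied in [Ab, 8.3] and [Ha]. It does not come from the isomorphism $O/p\simeq S/u^e$, since the partner of $\mu_p$ has special fibre $\alpha_p$. We shall show that it nevertheless extends to non-commutative groups.

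### 0.2. The main statement

Let $\mathfrak S=W(k)[[u]]$, with Frobenius $\varphi(u)=u^p$, and write $O=\mathfrak S/d$ with $u\mapsto\pi$. Let $F$ be a completed algebraic closure of $k((u))$ and put $\mathbb A=W(O_F)$. Let $\mathcal B$ be the category of flat $(p,u)$-complete $\mathfrak S$-algebras with a compatible Frobenius lift, with the flat topology. Let $\mathcal B_{\mathbb A}$ be the category of its objects under $\mathbb A$. For $0\ne a\in O_F$ define a sheaf on $\mathcal B_{\mathbb A}$ by
$$\mathcal A_a(B)=\{y\in B/p : y^p=ay\}.$$

A sheaf of groups on $\mathcal B_{\mathbb A}$ is *of type $p$* if it has a finite central series with quotients of the form $\mathcal A_a$. We call an extension of a finite constant group by a group of type $p$ a *Kisin group over $\mathbb A$*. A *Kisin group* is a sheaf of groups on $\mathcal B$ whose restriction to $\mathcal B_{\mathbb A}$ is of this kind. These notions do not involve $O$.

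For $s\in\mathfrak S$, a Kisin group is *$s$-bounded* if $s$ kills the first-order deformations of its trivial torsor; see 3.2 for the precise definition. For the sheaf attached to a Breuil–Kisin module, this says that $s$ kills the cokernel of Frobenius (7.3).

For $G\in\mathrm{Gr}_O$, let $G^\natural$ be the quotient of the sheaf $B\mapsto G(B/d)$ by the sections killed by an iterate of Frobenius.

**Theorem.** *The functor $G\mapsto G^\natural$ is an equivalence from $\mathrm{Gr}_O$ to the category of $d$-bounded Kisin groups. One has $G^\natural(\mathbb A)=G(\bar K)$. For $s\in\mathfrak S$, the group $G^\natural$ is $s$-bounded if and only if $s\,\omega_G=0$.*

The proof occupies Sections 1–6. As in [Ab], we build group schemes from torsors under groups of order $p$ after an extension of scalars, and then descend. No classification beyond order $p$ [TO] is assumed. The one deep external input is the computation of syntomic cohomology in weight one [BL], used only for $\mu_p$.

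Section 1 contains calculations with the prismatic envelopes of Bhatt and Scholze [BS].

Section 2 treats order $p$, using an exponential due to Drinfeld [Dr].

Section 3 contains the Main Lemma. It converts $d$-boundedness into a differential equation for the torsors occurring in a central series.

Sections 4 and 5 establish the equivalence over the completed algebraic closure of $K$.

Section 6 descends it to $O$. The contraction used there is a non-abelian relative of the $\varphi_1$-nilpotent lifts of [Ab, 1.2] and of the descent arguments in [ALB] and [It].

### 0.3. Relation to characteristic $p$ and to modules

The following consequences are proved in Section 7. Let $\Gamma$ be the absolute Galois group of $k((u))$. If $\operatorname{char}K=0$, the field of norms [Wi] identifies it with the absolute Galois group of $K(\pi^{1/p^\infty})$.

**Theorem A.** *Suppose that $\operatorname{char}K=0$. There is an equivalence $G\mapsto H$ between finite flat group schemes over $O$ with $p\,\omega_G=0$ and finite flat group schemes over $k[[u]]$ with $u^e\omega_H=0$. It preserves exact sequences and the $\Gamma$-group of geometric points. It restricts to an equivalence*
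$$\{G \text{ of period } p \text{ over } O\}\ \simeq\ \{H\text{ of period } p\text{ over } k[[u]] \text{ with } u^e\omega_H=0\}.$$

This is a case of the following integral analogue of Deligne's theorem [De].

**Theorem B.** *Let $(O',\pi')$ be a second pair like $(O,\pi)$, and let $N\ge1$. An isomorphism $O/\pi^N\simeq O'/\pi'^N$ taking $\pi$ to $\pi'$ induces an equivalence*
$$\{G\in\mathrm{Gr}_O:\pi^N\omega_G=0\}\ \simeq\ \{G'\in\mathrm{Gr}_{O'}:\pi'^N\omega_{G'}=0\}.$$
*It preserves exact sequences and the $\Gamma$-group of geometric points.*

For commutative $p$-groups, Theorems A and B can be read off from the classification in [La].

By a *$\psi$-module* we mean a finite $\mathfrak S$-module $L$, killed by a power of $p$ and without $u$-torsion, together with a linear map $\psi:L\to\varphi^*L$ that becomes bijective after inverting $u$.

**Theorem C.** *The objects of $\mathrm{Gr}_O$ of $p$-power order and nilpotency class $<p$ are equivalent to the $\psi$-modules $L$ with $d\cdot\operatorname{coker}\psi=0$, equipped with an $\mathfrak S$-Lie algebra structure of class $<p$ for which $\psi$ is a Lie homomorphism.*

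The zero bracket gives the statement of the Breuil–Kisin classification. If moreover $pL=0$ and $\operatorname{char}K=0$, one obtains $\mathrm{MF}^e_S$ by putting $M^0=\varphi^*L$, $M^1=\psi(L)$ and $\varphi_1(\psi l)=1\otimes l$.

We do not compare our functors with the earlier ones on commutative objects. In class $\ge p$ we claim no description by modules: the classifying objects are Kisin groups or, when $p\,\omega_G=0$, Hopf algebras over $k[[u]]$.

*Basic notation.*

- $\mathfrak m=(p,u)=(d,u)$, and completions are $\mathfrak m$-adic. We write $\varphi(x)=x^p+p\delta(x)$. The element $\delta(d)$ is a unit. If $\operatorname{char}K=p$ we take $d=p$.
- $\mathbb A$ is an $\mathfrak S$-algebra by $u\mapsto[u]$. The image of $x\in\mathbb A$ in $O_F$ is $\bar x$. For $a\in O_F$, the ideal $(p,[a])$ is written $(p,a)$.
- $O_C=\mathbb A/d$ is the valuation ring of a completed algebraic closure $C$ of $K$. The category $\mathrm{Gr}_{O_C}$ is defined like $\mathrm{Gr}_O$.
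- Formal schemes are $\pi$-adic, and finite schemes are identified with their completions. Recall that finite flat group schemes and their torsors are syntomic.

## 1. Flat $\delta$-rings

### 1.1. The site $\mathcal B$

A complete $\mathfrak S$-algebra is flat if and only if $(d,u)$ is a regular sequence on it. As usual, we bound the cardinalities of the objects of $\mathcal B$. A finite family $B\to B_i$ is a *cover* if $B/\mathfrak m\to\prod B_i/\mathfrak m$ is faithfully flat. The same then holds modulo every $\mathfrak m^n$, and completed base change preserves covers. The map $\mathfrak S\to\mathbb A$ is a cover.

Put $\mathcal O(B)=B$. For a finite $\mathfrak S$-module $L$, the functor $L\otimes\mathcal O$ is a sheaf with no higher cohomology on any object. This follows from flat descent modulo $\mathfrak m^n$ by passing to the limit.

Let $\varphi_*B$ be $B$ with its structure map composed with $\varphi$. Then $\varphi:B\to\varphi_*B$ is a morphism in $\mathcal B$, or in $\mathcal B_{\mathbb A}$. A sheaf $\mathcal X$ is *$\varphi$-separated* if all the maps $\mathcal X(B)\to\mathcal X(\varphi_*B)$ are injective. A section of a sheaf of groups is *$\varphi$-nilpotent* if an iterate of these maps kills it.

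### 1.2. Envelopes

Let $P\in\mathcal B$. Call a sequence $f=(f_1,\dots,f_r)$ in $P$ *regular* if it is Koszul-regular in $P/\mathfrak m$. The free $\delta$-algebra $P\{z_1,\dots,z_r\}$ is the polynomial ring in the $z_{j,n}=\delta^n(z_j)$. A monomial is *reduced* if all its exponents are $<p$. Part a) below is a form of [BS, Proposition 3.13].

**Lemma 1.2.1.** *a) Let $f$ be regular, and let $D=P\{f/d\}$ be the completion of $P\{z_1,\dots,z_r\}/(\delta^n(dz_j-f_j))_{j,n}$. Then $D\in\mathcal B$, and the reduced monomials form a basis of $D/\mathfrak m$ over $P/(\mathfrak m,f)$.*

*b) For $b,c\in P$, the completion of $P\{x\}/(\delta^n(\varphi(x)-cx-b))_n$ lies in $\mathcal B$. Modulo $\mathfrak m$, the reduced monomials form a basis of it over $P/\mathfrak m$.*

*Proof.* For one variable $x$ put $x_n=\delta^n(x)$. Suppose that $g=\gamma x_m+g'$, where $\gamma\in\mathfrak m$, $\delta(\gamma)$ is a unit, and $g'\in P[x_0,\dots,x_{m-1}]$. The sum and product rules for $\delta$ give
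$$\delta(g)=\varphi(\gamma)x_{m+1}+g'',\qquad g''\in P[x_0,\dots,x_m],\qquad g''\equiv\delta(\gamma)x_m^p+\delta(g')\bmod\mathfrak m .$$
Modulo $p$, the polynomial $\delta(g')$ has degree at most $1$ in $x_m$. So modulo $\mathfrak m$, $\delta(g)$ involves only $x_0,\dots,x_m$ and has degree $p$ in $x_m$, with unit leading coefficient. Also $\delta(g)$ has the same shape as $g$, so the argument can be repeated.

Apply this to $dz_j-f_j$ and to $px_1+x_0^p-cx_0-b$. In both cases the relations are Koszul-regular modulo $\mathfrak m$, and the quotient has the stated basis. By the local flatness criterion, the quotient modulo $\mathfrak m^n$ is flat over $\mathfrak S/\mathfrak m^n$ for every $n$. Hence the completion is flat. $\square$

For $B\in\mathcal B$, make $B[\varepsilon]$ a $\delta$-ring by $\varepsilon^2=\delta(\varepsilon)=0$. A *$\delta$-derivation* is an $\mathfrak S$-derivation $\partial:B\to B/d$ with $\partial\delta(b)=-b^{p-1}\partial b$. Equivalently, $b\mapsto b+\varepsilon\partial b$ is a $\delta$-homomorphism $B\to B[\varepsilon]/(d\varepsilon)$.

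In the situation of 1.2.1 a), let $R$ be the completion of $P/(d,f)$. It is flat over $O$, and $D/d$ is the completed free $R$-module on the reduced monomials.

**Lemma 1.2.3.** *Suppose that $P\in\mathcal B_{\mathbb A}$.*

*a) Every $p$-th power in $D$ lies in $P+(p,d^p)D$. If $f_j=U-v$ with $\delta(U)=\delta(v)=0$, then $z_{j,n}^p\in(p,d^p,vd)D$ for all $n$.*

*b) There are $P$-linear $\delta$-derivations $\partial_j:D\to D/d$ with $\partial_jz_j=1$ and $\partial_jz_i=0$ for $i\neq j$. If $c\in O_C$ and $b\in D/d$ satisfy $\partial_jb\in c(D/d)$ for all $j$, then $b\in R+c(D/d)$.*

*Proof.* a) Let $D_1=D/(p,d^p)$, let $P_1$ be the image of $P$ in $D_1$, and let $w:D\to W(D_1)$ be the canonical $\delta$-map. Then $w(d)=[d]+V\theta$, where $\theta\in W(P_1)$ is a unit because its initial component is $\delta(d)$. Since $d^p=0$ in $D_1$, we have $[d]w(z_j)=[f_j]$. Therefore
$$w(f_j)-[f_j]=V\bigl(\theta\, w(\varphi z_j)\bigr),$$
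and so $w(\varphi z_j)\in W(P_1)$. Applying $\delta^n$ and taking initial components gives $z_{j,n}^p\in P_1$. The subring $P_1$ is closed: either $D_1$ is discrete, or $d=p$ and $P_1=R$. This proves the first assertion.

If $f_j=U-v$, then $w(f_j)-[f_j]=[v+f_j]-[v]-[f_j]$. All its components are divisible by $vf_j$. Hence $w(\varphi z_j)$ lies in the $\delta$-ideal $W(vdD_1)$, which gives the second assertion.

b) The $\delta$-map from $P\{z_1,\dots,z_r\}$ to $D[\varepsilon]/(d\varepsilon)$ that adds $\varepsilon$ to $z_j$ kills the relations. This defines $\partial_j$, and
$$\partial_jz_{j,n}=(-1)^n(z_{j,0}\cdots z_{j,n-1})^{p-1}.$$
For $m=\sum m_np^n$ in base $p$, put $z_j^{[m]}=\prod_n z_{j,n}^{m_n}$. For $m>0$, expand $\partial_jz_j^{[m]}$ by the Leibniz rule. The least $n$ with $m_n\ne0$ contributes a unit times $z_j^{[m-1]}$. Every other term contains some factor $z_{j,i}^p$. By a), such a term is, modulo $\pi$, an $R$-multiple of some $z_j^{[m']}$ with $m'<m-1$.

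It follows that $(\partial_j)_j:(D/d)/R\to(D/d)^r$ is injective modulo $\pi$. Both modules are torsion-free and separated. So the map is injective, and it remains injective modulo each $\pi^n$. If $c$ divides $\pi^n$, multiplication by $\pi^n/c$ shows that it is injective modulo $c$. $\square$

### 1.3. Sheaves attached to formal schemes

For a formal scheme $X$ over $O$, put $\underline X(B)=X(B/d)$. This is a sheaf on $\mathcal B$. For $X$ over $O_C$, the same formula, with $O_C$-morphisms, defines a sheaf $\underline X$ on $\mathcal B_{\mathbb A}$. The construction preserves fibre products.

Call $P\in\mathcal B_{\mathbb A}$ *perfect* if $\varphi$ is bijective, so that $P=W(P/p)$. A formal $O_C$-scheme is *standard* if it has the form $\operatorname{Spf}P\langle x_1,\dots,x_n\rangle/(d,f)$ with $P$ perfect and $f$ regular. It is *large* if one can take $n=0$. It is *admissible* if it is Zariski locally standard. A syntomic scheme over an admissible one is admissible. The variables $x_i$ and their roots always have $\delta=0$.

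**Lemma 1.3.1.** *a) If $X=\operatorname{Spf}P/(d,f)$ is large, then $P\{f/d\}$ represents $\underline X$.*

*b) A syntomic covering $Y\to X$ induces an epimorphism $\underline Y\to\underline X$.*

*c) Let $X$ be standard and let $P'$ be a perfect cover of $P\langle x^{1/p^\infty}\rangle$. Put $X'=\operatorname{Spf}P'/(d,f)$. Then $X'\to X$ is faithfully flat, $\underline X'\to\underline X$ is an epimorphism, and all fibre powers of $X'$ over $X$ are large.*

*Proof.* a) Since $P/p$ is perfect, a ring map $P\to B/d$ lifts uniquely to $P\to B$. By uniqueness the lift commutes with $\varphi$. It extends to $P\{f/d\}$ exactly when $f$ maps into $dB$.

b) Zariski locally, a syntomic scheme over $B/d$ is $\operatorname{Spf}B\langle x\rangle/(d,g)$ with $g$ regular. By 1.2.1 a), the corresponding rings $B\langle x\rangle\{g/d\}$ cover $B$.

c) Faithful flatness is clear. A point of $\underline X(B)$ gives a $\delta$-map $P\to B$ and lifts $b_i\in B$ of its coordinates. It lifts to $\underline X'$ over the cover $(B\hat\otimes_PP')\{(x-b)/d\}$. A fibre power of $X'$ is defined, in a completed tensor power of $P'$ over $P$, by the regular sequence consisting of $f(x^{(0)})$ and the $x^{(0)}-x^{(i)}$. $\square$

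## 2. Group schemes of order $p$

In Sections 2–5 all sheaves are on $\mathcal B_{\mathbb A}$.

### 2.1. The sheaves $\mathcal A_a$

Up to isomorphism, $\mathcal A_a$ depends only on the valuation of $a$. It is $\varphi$-separated, because $\varphi(y)=ay$. By 1.2.1 b) the sequence
$$0\to\mathcal A_a\to\mathcal O/p\xrightarrow{\varphi-a}\mathcal O/p\to0\tag{2.1.1}$$
is exact. Thus $H^1(B,\mathcal A_a)=(B/p)/(\varphi-a)$ and $H^2(B,\mathcal A_a)=0$. Every torsor has the form $\mathcal T_b=\{y:y^p-ay=b\}$.

Let $\alpha\in\mathbb A\setminus p\mathbb A$ satisfy $\varphi(\alpha)=c\alpha$ with $c\in\mathbb A$. Then $\bar c=\bar\alpha^{p-1}$. Put $T_\alpha=\ker(\varphi-c:\mathcal O\to\mathcal O)$. By 1.2.1 b) and the snake lemma, $T_\alpha/p=\mathcal A_{\bar c}$. For $t\in T_\alpha(B)$ put
$$e_n(t)=t(t-\alpha)\cdots(t-(n-1)\alpha)/n!.$$
Vandermonde's identity gives $e_n(t+t')=\sum_i e_i(t)e_{n-i}(t')$.

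**Lemma 2.1.2.** *All $e_n(t)$ lie in $B$. If $\alpha$ is a Teichmüller element, the algebra $E_\alpha$ representing $T_\alpha$ is the completed free $\mathbb A$-module on the $e_n$. In that case, elements of $E_\alpha/p$ and of $E_\alpha/d$ are determined by their values at the points $t=m\alpha$, $m\ge0$.*

*Proof.* Put $t_0=t$ and $t_{i+1}=(\alpha^{p^i(p-1)}t_i-t_i^p)/p$. By induction, $t_i\in B$ and $\varphi(t_i)=c^{p^i}t_i$.

For $n=\sum n_ip^i$ in base $p$, the monomial $\prod t_i^{n_i}$ is $\alpha^n$ times an integer-valued polynomial of degree $n$ in $t/\alpha$. Its leading coefficient has the $p$-adic valuation of $1/n!$. So these monomials and the $e_n$ are related by an invertible triangular matrix over $\mathbb Z_{(p)}[\alpha]$.

If $\alpha$ is Teichmüller, then $t_i=\delta^i(t)$ and 1.2.1 b) applies. The last assertion follows from $e_n(m\alpha)=\alpha^n\binom mn$. $\square$

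### 2.2. The logarithm

In this subsection $\operatorname{char}K=0$. Choose compatible primitive roots of unity. Put $q=[(\zeta_p,\zeta_{p^2},\dots)]\in\mathbb A$ and $h=q-1$. Changing $d$ by a unit of $\mathbb A$, we may take $d=\varphi(h)/h$, so that $\bar d=\bar h^{p-1}$.

Let $\mathbb G^\delta(B)$ be the group of units $x$ with $\delta(x)=0$. Let $\mathbb G^1$ be the subgroup where $x\equiv1\bmod d$, and let $\mu^\delta$ be the subgroup where $x^p=1$. The next lemma is due to Drinfeld [Dr]; we include a proof.

**Lemma 2.2.1.** *The map $\exp(t)=\sum_n e_n(t)d^n$ is an isomorphism $T_h\to\mathbb G^1$.*

*Proof.* The series $\sum e_n(t)X^n=(1+hX)^{t/h}$ is multiplicative in $t$. Both $\varphi(\exp t)$ and $(\exp t)^p$ equal its value at $X=d\varphi(d)$. So $\exp$ is a homomorphism to $\mathbb G^1$.

The proof of 1.2.1 also works over $\mathbb Z_p[[h]]$. Hence both functors are represented by complete flat algebras over that ring, and it suffices to check the assertion modulo $h$. There we compare, on $p$-complete $p$-torsion-free $\delta$-rings, the solutions of $\varphi(t)=pt$ with the elements $w=1+pz$ satisfying $\varphi(w)=w^p$. The map is $t\mapsto e^{pt}$.

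In both cases $t^p$, respectively $z^p$, is divisible by $p$. The mutually inverse series $(e^{pt}-1)/p$ and $p^{-1}\log(1+pz)$ have coefficients in $\mathbb Z_p$. They therefore converge and give the required bijection. $\square$

The map $\mathbb G^\delta\to\underline{\mathbb G}_m$ is an epimorphism, since a unit $b$ lifts over the cover $B\langle x\rangle\{(x-b)/d\}$. The $p$-th power map on $\mathbb G^\delta$ is an epimorphism too. The snake lemma gives
$$1\to\mu^\delta\to\underline\mu_p\xrightarrow{\log}\mathcal A_{\bar d}\to0.\tag{2.2.2}$$
Explicitly, if $\tilde x\in\mathbb G^\delta$ lifts $x$ and $\tilde x^p=\exp t$, then $\log x=t\bmod p$. In particular,
$$\log x\equiv(\tilde x^p-1)/d \bmod (p,d),\qquad \log\zeta_p=\bar h.\tag{2.2.3}$$

### 2.3. All groups of order $p$

**Proposition 2.3.1.** *For $A\in\mathrm{Gr}_{O_C}$ of order $p$ there is an exact sequence*
$$1\to\mathcal K_A\to\underline A\to\mathcal A_a\to0,$$
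*where $a\mid\bar d$, and $\mathcal K_A$ is $\mu^\delta$ if $A\simeq\mu_p$ and trivial otherwise. Every non-zero $a$ dividing $\bar d$ occurs.*

*Proof.* In characteristic $p$, $A$ is the additive group $y^p=ay$ by [TO], and there is nothing to prove. In characteristic $0$, the case $\mu_p$ is (2.2.2).

By [TO], the remaining groups are the $A_\lambda$, where $\lambda\in O_F$ is a non-unit dividing $\bar h$. The points of $A_\lambda$ in a flat algebra are the $x\in\mu_p$ with $x\equiv1\bmod[\lambda]$. Put $\alpha=[\bar h/\lambda]$ and $a=\bar\alpha^{p-1}$. The sections of $\mathcal A_{\bar d}$ divisible by $\lambda$ form $\lambda\mathcal A_a$. We show that $\log$ maps $\underline A_\lambda$ isomorphically onto this sheaf. Note that $d\in(p,\lambda)$.

*The image lies in $\lambda\mathcal A_a$.* Write $\tilde x=1+db+[\lambda]b'$. Since $B/d$ has no $[\lambda]$-torsion, $(\tilde x^p-1)/d$ is congruent to $((1+db)^p-1)/d$ modulo $[\lambda]$. So it lies in $(p,\lambda)B$. Now use (2.2.3).

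*Injectivity.* Let $1+\xi\in\mu^\delta(B)$ with $\xi\in(p,\lambda)B$. Then $\varphi(\xi)=0$, and $\xi^p$ is a unit multiple of $p\xi$.

The $\delta$-ring $B/[\lambda]$ is $p$-torsion-free and $p$-adically separated. Suppose that $\xi=p^n\xi'$ in this ring, with $n\ge1$. Then $\varphi(\xi')=0$, so $p\mid\xi'^p$, and hence $p^{np}\mid\xi$. It follows that $\xi\in[\lambda]B$.

Next, $B/p$ has no $\lambda$-torsion, so $[\lambda]^n\mid\xi$ implies $[\lambda]^{np}\mid\xi$. Thus $\xi=0$.

*Surjectivity.* The element $\kappa=(\zeta_p-1)/\alpha$ of $O_C$ is a unit multiple of $[\lambda]$. The series $x=\sum e_n\kappa^n$ converges in $E_\alpha/d$, and its value at $t=m\alpha$ is $\zeta_p^m$. By 2.1.2, $x^p=1$, so $x\in\underline A_\lambda(E_\alpha)$. By 2.1.2 and (2.2.3), $\log x=\lambda t$. Since $T_\alpha\to\mathcal A_a$ is an epimorphism, the proof is complete. $\square$

**Proposition 2.3.2.** *For $A$ as above and admissible $X$, the map $A(X)\to\operatorname{Hom}(\underline X,\mathcal A_a)$ is bijective. Likewise $\Delta(X)=\operatorname{Hom}(\underline X,\Delta)$ for a finite constant group $\Delta$.*

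*Proof.* By 1.3.1 c), we may assume that $X=\operatorname{Spf}R$ is large, with $\underline X$ represented by $D$.

Let $Y$ be finite and generically étale over $O_C$, and let $g\in Y(D/d)$. Each $\partial_j\circ g$ is a derivation of the coordinate ring of $Y$ into a torsion-free module, so it is zero. By 1.2.3 b), $Y(D/d)=Y(R)$. This settles every case except $A=\mu_p$.

For $\mu_p$ we use [BL, Theorem 7.5.6]: for a $p$-complete ring $R$, the syntomic complex $\mathbb Z_p(1)(R)$ is naturally the $p$-completion of $R\Gamma_{\text{ét}}(R,\mathbb G_m)[-1]$.

Our $R$ is quasiregular semiperfectoid, with initial prism $D$ [BS, §7]. After trivialising the Breuil–Kisin twist over $\mathbb A$, the syntomic complex is
$$\varphi/d'-1:\ \varphi^{-1}(dD)\to D$$
for a fixed generator $d'$ of $d\mathbb A$. Moreover $\varphi$ identifies $D/\varphi^{-1}(dD)$ with $R\subset D/d$ [BS, Theorem 12.2]. Since $R/p$ injects into $D/(p,d)$, taking $H^0$ modulo $p$ gives a natural isomorphism
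$$\beta:\mu_p(R)\simeq\{y\in D/p:y^p=d'y\}\simeq\mathcal A_{\bar d}(D).$$

Thus $\beta^{-1}\circ\log$ is a natural endomorphism of $\mu_p$ on large schemes. Descend it along the cover of $\mu_p$ obtained by extracting all $p$-power roots of the coordinate. We find that it comes from an endomorphism of the group scheme $\mu_p$. This endomorphism is non-trivial by (2.2.3), so it is an automorphism. $\square$

## 3. Kisin groups and the Main Lemma

### 3.1. First properties

An extension of $\varphi$-separated groups is $\varphi$-separated. Hence Kisin groups are $\varphi$-separated.

Let $\mathcal G$ be an extension of a constant group $\Delta$ by a group $\mathcal G_0$ of type $p$. Since $H^1(\mathbb A,\mathcal A_a)=0$, all $\mathcal G_0$-torsors over $\mathbb A$ are trivial. Therefore
$$\mathcal G\simeq\Delta\times\mathcal G_0\quad\text{as sheaves of sets.}\tag{3.1.1}$$

### 3.2. Deformations of the trivial torsor

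A *thickening* is a surjection $\tilde B\to B$ in $\mathcal B_{\mathbb A}$ whose kernel $I$ satisfies $I^2=\delta(I)=0$. Let $\operatorname{Def}_{\mathcal G}(\tilde B,I)$ be the pointed set of isomorphism classes of $\mathcal G$-torsors over $\tilde B$ with a trivialisation over $B$.

**Definition.** A Kisin group $\mathcal G$ is *$s$-bounded* if every morphism of thickenings $(\tilde B_1,I_1)\to(\tilde B_2,I_2)$ that takes $I_1$ into $sI_2$ induces the trivial map on $\operatorname{Def}_{\mathcal G}$.

The Frobenius of $\tilde B$ factors through $B$. So $\mathcal Q(\tilde B)\to\mathcal Q(B)$ is injective whenever $\mathcal Q$ is $\varphi$-separated. Applying this to covers of $\tilde B$, we see that deformations of $\mathcal Q$-torsors have no non-trivial automorphisms.

**Lemma 3.2.1.** *a) $\operatorname{Def}_{\mathcal A_a}(\tilde B,I)=I/(p,a)I$.*

*b) Let $0\to\mathcal A_a\to\mathcal G\to\mathcal Q\to1$ be a central extension with $\mathcal Q$ of type $p$. Then $\operatorname{Def}_{\mathcal A_a}$ acts freely on $\operatorname{Def}_{\mathcal G}$, with orbit set $\operatorname{Def}_{\mathcal Q}$. If $\mathcal G$ is $d$-bounded, then $\mathcal Q$ is $d$-bounded and $a\mid\bar d$.*

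*c) If $\mathcal G/\mathcal G_0$ is finite constant, then $\operatorname{Def}_{\mathcal G}=\operatorname{Def}_{\mathcal G_0}$.*

*Proof.* Part a) follows from (2.1.1), since $\varphi(I)=0$. Part c) holds because finite étale torsors deform uniquely.

For b), the action is by twisting, and its orbits are the non-empty fibres over $\operatorname{Def}_{\mathcal Q}$. An isomorphism between a deformation and its twist by $\mathcal T$ induces the identity on the associated $\mathcal Q$-torsor. It therefore trivialises the deformation $\mathcal T$. So the action is free.

A $\mathcal Q$-deformation lifts to a $\mathcal G$-torsor over $\tilde B$, because $H^2(\tilde B,\mathcal A_a)=0$. Over $B$, the given trivialisation reduces this lift to some $\mathcal T_b$. Lift $b$ to $\tilde b\in\tilde B/p$ and twist by $\mathcal T_{-\tilde b}$. This produces a $\mathcal G$-deformation, proving surjectivity.

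The last assertion follows from this surjectivity, the injectivity of $\operatorname{Def}_{\mathcal A_a}\to\operatorname{Def}_{\mathcal G}$, and a). $\square$

### 3.3. The differential equation

**Main Lemma.** *In the situation of 3.2.1 b), suppose that $\mathcal G$ is $d$-bounded. Let $x\in\mathcal Q(B)$, and let $\mathcal T_b$ be the torsor of its lifts to $\mathcal G$, with $b\in B$. Then $\partial b\in(p,a)(B/d)$ for every $\mathbb A$-linear $\delta$-derivation $\partial:B\to B/d$.*

*Proof.* Consider
$$\tilde B=\{r+\varepsilon r'\in B[\varepsilon] : r'\bmod d=\partial r\}.$$
This is a $\delta$-subalgebra of $B[\varepsilon]$. It is an extension of $B$ by $d\varepsilon B\simeq B$, so it is flat and complete, and it is a thickening of $B$. Choose $c\in B$ lifting $\partial b$. Then $\tilde b=b+\varepsilon c$ lies in $\tilde B$.

Let $\mathcal P$ be the $\mathcal G$-torsor over $\tilde B$ induced from $\mathcal T_{\tilde b}$. The equivariant embedding $\mathcal T_b\subset\mathcal G$ trivialises $\mathcal P$ over $B$. The inclusion $\tilde B\subset B[\varepsilon]$ maps the first thickening ideal into $d$ times the second. By $d$-boundedness, the trivialisation extends over $B[\varepsilon]$.

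In other words, over $B[\varepsilon]$, the torsor $\mathcal T_{\tilde b}$ is the torsor of lifts of some $\tilde x\in\mathcal Q(B[\varepsilon])$ that reduces to $x$. Since $\mathcal Q$ is $\varphi$-separated, $\tilde x$ is the constant extension of $x$. Hence $\mathcal T_{b+\varepsilon c}\simeq\mathcal T_b$ over $B[\varepsilon]$.

So $\varepsilon c\equiv y^p-ay\bmod p$ for some $y=y_0+\varepsilon y_1$. Comparing coefficients of $\varepsilon$ gives $c\equiv-ay_1\bmod p$. $\square$

## 4. The functor $G\mapsto G^\natural$ over $O_C$

### 4.1. Exactness

Let $G\in\mathrm{Gr}_{O_C}$. Let $\mathcal K_G\subset\underline G$ be the normal subgroup of $\varphi$-nilpotent sections, and put $G^\natural=\underline G/\mathcal K_G$. Since $\varphi$ kills $\mu^\delta$, this agrees with the notation of 2.3.1, and $A^\natural=\mathcal A_a$.

If $G\ne1$ has $p$-power order, take the closure of a central subgroup of order $p$ of $G(C)$. This gives a central extension in $\mathrm{Gr}_{O_C}$
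$$1\to A\to G\to Q\to1,\qquad |A|=p.\tag{4.1.1}$$

**Proposition 4.1.2.** *For every such extension, $1\to A^\natural\to G^\natural\to Q^\natural\to1$ is exact. For every $G\in\mathrm{Gr}_{O_C}$, the sheaf $G^\natural$ is a Kisin group over $\mathbb A$.*

*Proof.* First, a central extension of $\mu^\delta$ by $\mathcal A_a$ splits. Indeed, $\mu^\delta$ is represented by $\mathbb A[x]/(x^p-1)$, and $\mathcal O/p$ is acyclic. So the push-out to $\mathcal O/p$ is classified by the Hochschild group $H^2(\mu_{p,O_F},O_F)=0$. By (2.1.1), the extension then comes from a homomorphism $\mu^\delta\to\mathcal O/p$. This is zero, because $H^1(\mu_{p,O_F},O_F)=0$.

Now let $\mathcal K$ have a finite central series with quotients $\mu^\delta$. In any central extension of $\mathcal K$ by $\mathcal A_a$, the $\varphi$-nilpotent sections map isomorphically onto $\mathcal K$. For $\mathcal K=\mu^\delta$ this follows from the splitting. In general, the $\varphi$-nilpotent sections above the first term of the series form a normal subgroup. Divide by it and use induction.

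We prove by induction on $|G|$ that $\mathcal K_G$ has such a series. By 1.3.1 b), $\underline G/\mathcal K_A$ is a central extension of $\underline Q$ by $\mathcal A_a$. Restricting it to $\mathcal K_Q$ gives $\mathcal K_G/\mathcal K_A\simeq\mathcal K_Q$. This completes the induction and proves exactness.

For arbitrary $G$, the identity component $G^0$ has $p$-power order, and $G/G^0$ is constant. So $\mathcal K_G=\mathcal K_{G^0}$, and $G^\natural$ is a Kisin group. $\square$

### 4.2. Recovering the conormal module

Put $\nu_G=\operatorname{Ext}^1_{O_C}(\omega_G,O_C)$. It has the same annihilator as $\omega_G$.

**Proposition 4.2.1.** *There is a bijection $\operatorname{Def}_{G^\natural}(\tilde B,I)=\nu_G\otimes_{\mathbb A}I$, functorial in the thickening. Hence $G^\natural$ is $s$-bounded if and only if $s\,\omega_G=0$.*

*Proof.* By 1.3.1 b) and flat descent, $\underline G$-torsors over $B$ are the same as $G$-torsors over $B/d$. The co-Lie complex of $G$ is $\omega_G$ in degree $0$. So deformation theory [Il, VII, 2.4] gives $\operatorname{Def}_{\underline G}=\nu_G\otimes I$. We must show that $\operatorname{Def}_{\underline G}\to\operatorname{Def}_{G^\natural}$ is bijective.

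By 3.2.1 c), we may assume that $G$ has $p$-power order. For (4.1.1), the map $\nu_G\to\nu_Q$ is surjective. So $\operatorname{Def}_{\underline Q}$ is the orbit set of $\operatorname{Def}_{\underline A}$ acting on $\operatorname{Def}_{\underline G}$. By 3.2.1 b) and induction, we are reduced to order $p$. By 2.3.1, only $G=\mu_p$ remains.

For $\mu_p$ both sides are $I/(p,d)I$. Every element of $I$ is the image of $\varepsilon$ under a morphism $\mathbb A[\varepsilon]\to\tilde B$. So our map is multiplication by a fixed element of $O_C/p$. This element is a unit provided that the map has trivial kernel for $\mathbb A[\varepsilon]$.

A class in that kernel is induced from a deformation of the trivial $\mu^\delta$-torsor. By descent, this is a $\mu_p$-torsor $\mathbb A[\varepsilon][x]/(x^p-1-\varepsilon b)$ with a $\delta$-structure compatible with the action and with the point $x=1$, $\varepsilon=0$. Since $\varphi$ kills $\mu^\delta$, the element $\varphi(x)$ is invariant. It therefore lies in $1+\varepsilon\mathbb A$.

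Now $\varphi(x)^p=\varphi(1+\varepsilon b)=1$, so $\varphi(x)=1$. The congruence $x^p\equiv\varphi(x)\bmod p$ gives $p\mid b$. Thus the class is trivial.

The last assertion follows. For the "only if" part, use the endomorphism $\varepsilon\mapsto s\varepsilon$ of $\mathbb A[\varepsilon]$. $\square$

### 4.3. Recovering the points

**Proposition 4.3.1.** *For admissible $X$, the map $G(X)\to\operatorname{Hom}(\underline X,G^\natural)$ is bijective.*

*Proof.* As a scheme, $G$ is the product of $G^0$ and a finite set. By 2.3.2 we may therefore use (4.1.1) and assume the result for $A$ and $Q$.

Two points with the same image agree in $Q(X)$. They differ by a point of $A(X)$, which must be trivial. This proves injectivity.

A morphism $\xi:\underline X\to G^\natural$ determines a point of $Q(X)$. This point lifts to $G$ over the syntomic cover $Y=X\times_QG$. After correcting the lift by an element of $A(Y)$, we obtain a point of $G(Y)$ inducing $\xi|_Y$. It descends to $X$, by injectivity over $Y\times_XY$. $\square$

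The inductive step uses no group law on $G$. It needs only that $G\to Q$ is an $A$-torsor and that the map from $\underline G$ is equivariant and covers $\underline Q\to Q^\natural$.

## 5. Essential surjectivity over $O_C$

**Proposition 5.1.** *Every $d$-bounded Kisin group $\mathcal G$ over $\mathbb A$ is isomorphic to $G^\natural$ for some $G\in\mathrm{Gr}_{O_C}$.*

*Proof.* Suppose first that $\mathcal G\neq 1$ is of type $p$. Write it as a central extension of $\mathcal Q$ by $\mathcal A_a$. By 3.2.1 b), 2.3.1 and induction, $a\mid\bar d$, $\mathcal A_a=A^\natural$ and $\mathcal Q=Q^\natural$ for a $p$-group scheme $Q$. Let $\mathcal T$ be the $\mathcal A_a$-torsor $\underline Q\times_{\mathcal Q}\mathcal G$ over $\underline Q$.

*Step 1: trivialising $\mathcal T$.* Let $X$ be a connected component of $Q$. It is local and syntomic, so $X=\operatorname{Spf}\mathbb A\langle x\rangle/(d,f)$ is standard. Put $P=\mathbb A\langle x^{1/p^\infty}\rangle$ and $D=P\{f/d\}$. Over $D$, write $\mathcal T=\mathcal T_b$.

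We have $p\in[a]O_C$ and $a\mid\bar d$. So the Main Lemma and 1.2.3 b) give
$$b\in P/p+a(D/p).$$
Let $\varpi\in aO_F$ and $c\in D/p$. By 1.2.3 a), $c^p=r+\bar d^{\,p}c'$ with $r\in P/p$. Therefore
$$\varpi c=(\varpi/a)^pr+(\varpi\bar d/a)^pc'-(\varphi-a)(\varpi c/a).$$
Apply this identity repeatedly, with $\varpi_0=a$ and $\varpi_{n+1}=(\varpi_n\bar d/a)^p$. We have $\varpi_1=\bar d^{\,p}$ and $\varpi_n^p\mid\varpi_{n+1}$, so $\varpi_n\to0$. In the limit, $b\equiv r_\infty$ modulo $(\varphi-a)(D/p)$, for some $r_\infty\in P/p$.

Let $P'$ be the Witt ring of the completed perfection of $(P/p)[y]/(y^p-ay-r_\infty)$. Before completion, this perfection is a filtered colimit of faithfully flat $P/p$-algebras. So $P'$ is a perfect cover of $P$. The torsor $\mathcal T$ is trivial over $\underline X'$, where $X'=\operatorname{Spf}P'/(d,f)$.

*Step 2: the scheme $G$.* By 1.3.1 c) and 2.3.2, the cocycle of $\mathcal T$ for the cover $\underline X'\to\underline X$ comes from a unique cocycle in $A(X'\times_XX')$. By flat descent it defines an $A$-torsor over $X$. Taking the union over all components gives an $A$-torsor $G\to Q$. It carries an equivariant map $\underline G\to\mathcal T\to\mathcal G$.

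*Step 3: the group law.* By the remark after 4.3.1, $G(Y)=\operatorname{Hom}(\underline Y,\mathcal G)$ for all admissible $Y$. The powers of $G$ are admissible. So Yoneda's lemma gives a group law on $G$ for which $\underline G\to\mathcal G$ is a homomorphism.

Then $G$ is a central extension of $Q$ by $A$, and so lies in $\mathrm{Gr}_{O_C}$. Since $\mathcal G$ is $\varphi$-separated, we get a map $G^\natural\to\mathcal G$. It is an isomorphism by 4.1.2.

For general $\mathcal G$, use (3.1.1). By 3.2.1 c) and the case just treated, $\mathcal G_0=G_0^\natural$. The scheme $G=\Delta\times G_0$ satisfies $G(Y)=\operatorname{Hom}(\underline Y,\mathcal G)$, so it acquires a group law as in Step 3. The map $\underline G\to\mathcal G$ is an epimorphism with kernel $\mathcal K_{G_0}=\mathcal K_G$. $\square$

## 6. Descent to $O$

From now on, sheaves are on $\mathcal B$.

### 6.1. Contractions

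Call a surjection $B'\to B$ in $\mathcal B$, with kernel $J$, a *contraction* if:

1. $\varphi(J)\subset(p,ud)J$;
2. some $\delta$-derivation $\partial:B'\to B'/d$ induces an injection $J/\mathfrak mJ\to B'/\mathfrak mB'$.

**Lemma 6.1.1.** *For a contraction and a $d$-bounded Kisin group $\mathcal G$, the map $\mathcal G(B')\to\mathcal G(B)$ is bijective.*

*Proof.* Both conditions survive completed base change from $\mathfrak S$ to $\mathbb A$ and to $\mathbb A\hat\otimes_{\mathfrak S}\mathbb A$. By the sheaf property, we may therefore work in $\mathcal B_{\mathbb A}$, with $\partial$ linear over $\mathbb A$.

The ideal $J$ is nil modulo $\mathfrak m$, so the assertion holds for constant groups. By (3.1.1) and induction, we may assume that we are in the situation of 3.2.1 b) and that the assertion holds for $\mathcal Q$.

Since $a\mid\bar d$, condition 1 shows that $\varphi/a$ is defined and topologically nilpotent on $J/p$. So $\varphi-a:J/p\to a(J/p)$ is bijective.

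Let $g\in\mathcal G(B)$. Its image in $\mathcal Q(B)$ lifts uniquely to $x\in\mathcal Q(B')$. Write the torsor of lifts of $x$ as $\mathcal T_b$. After a translation, we may assume that $b\in J$ and that $g$ is the point $y=0$ over $B$.

By the Main Lemma, $\partial b\in[a](B'/d)$. By condition 2, $\partial:J/d\to B'/d$ stays injective modulo $[a]$, as at the end of the proof of 1.2.3. Hence $b\in(p,a)J$. So $y^p-ay=b$ has exactly one solution in $J/p$, and $g$ has exactly one lift. $\square$

### 6.2. Forgetting the $O_C$-structure

For a formal $O_C$-scheme $X$, write $\underline X^O$ for the sheaf on $\mathcal B$ attached to $X$ regarded as an $O$-scheme. On $\mathcal B_{\mathbb A}$ it contains $\underline X$.

**Proposition 6.2.1.** *For admissible $X$ and a $d$-bounded Kisin group $\mathcal G$, the restriction map $\operatorname{Hom}_{\mathcal B}(\underline X^O,\mathcal G)\to\operatorname{Hom}_{\mathcal B_{\mathbb A}}(\underline X,\mathcal G)$ is bijective.*

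*Proof.* Suppose that a ring lies in $\mathcal B$ through $u\mapsto v$. Let $U$ be an element with $\delta(U)=0$ and $U\equiv v\bmod d(v)$. Then $d(U)=c\,d(v)$, and applying $\delta$ shows that $c$ is a unit. So the two structures $u\mapsto U$ and $u\mapsto v$ define the same ideals $(d)$, $\mathfrak m$ and $(p,ud)$. Both make the ring an object of $\mathcal B$, with the same covers.

A point of $\underline X^O(B)$ gives a map $O_C\to B/d$, which lifts to a $\delta$-map $\mathbb A\to B$. The image of $[u]$ is congruent to $u$ modulo $d$. By the preceding paragraph, the covers of 1.3.1 c) also induce epimorphisms of the sheaves $\underline X^O$. We may therefore assume that $X$ is large, with $\underline X$ represented by $D$.

Let $v\in D$ be the image of $[u]$, and put
$$D'=D\langle U\rangle\{(U-v)/d\},\qquad\delta(U)=0,\qquad z=(U-v)/d(v).$$
Regard $D'$ as an object of $\mathcal B$ through $u\mapsto U$. The same description of points shows that $D'$ represents $\underline X^O$. Our map is induced by the retraction $D'\to D$ given by $U\mapsto v$, $z\mapsto0$. It remains to show that this retraction is a contraction.

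Its kernel $J$ is topologically generated by the $\delta^n(z)$, and $D'=D\oplus J$. Since $d^p\in(p,vd)$, Lemma 1.2.3 a) gives
$$\varphi(J)\subset(p,vd)D'\cap J=(p,vd)J.$$
This is condition 1. By 1.2.3 b), the $\delta$-derivation with $\partial z=1$ has kernel $D/\mathfrak m$ on $D'/\mathfrak m$. This gives condition 2. Now apply 6.1.1. $\square$

### 6.3. Proof of the Theorem

For $G\in\mathrm{Gr}_O$, the restriction of $G^\natural$ to $\mathcal B_{\mathbb A}$ is $(G\otimes O_C)^\natural$. So $G^\natural$ is a Kisin group by 4.1.2. The assertion on boundedness is 4.2.1. The equality $G^\natural(\mathbb A)=G(O_C)=G(\bar K)$ is 4.3.1 for $X=\operatorname{Spf}O_C$. It is $\Gamma$-equivariant by functoriality.

Put $Z^n=\operatorname{Spf}(O_C\hat\otimes_O\cdots\hat\otimes_OO_C)$, with $n+1$ factors. It is large for each of its $O_C$-structures. Indeed, take for $P$ the tensor power of $\mathbb A$ over $W(k)$, completed with respect to the chosen factor. Take for $f$ the differences between that factor's copy of $[u]$ and the other copies. Consequently every finite syntomic $Z^n$-scheme is admissible for each structure.

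*Full faithfulness.* Let $X$ be finite and syntomic over $O$. Apply 4.3.1 and 6.2.1 to $X\times Z^0$ and $X\times Z^1$. By descent,
$$G(X)=\operatorname{Hom}(\underline X,G^\natural).$$
If $X=G_1$ is a group scheme in $\mathrm{Gr}_O$, any map from $\underline G_1$ to a $\varphi$-separated sheaf factors through $G_1^\natural$. Thus
$$\{\text{morphisms of schemes }G_1\to G\}=\{\text{morphisms of sheaves of sets }G_1^\natural\to G^\natural\}.\tag{6.3.1}$$
The functor preserves products, so homomorphisms correspond to homomorphisms.

*Essential surjectivity.* Let $\mathcal G$ be $d$-bounded. By 5.1, its restriction to $\mathcal B_{\mathbb A}$ is $G_C^\natural$ for some $G_C\in\mathrm{Gr}_{O_C}$. By 4.3.1 and 6.2.1, all the pull-backs of $G_C$ to $Z^n$ represent the same functor $Y\mapsto\operatorname{Hom}(\underline Y^O,\mathcal G)$ on finite syntomic $Z^n$-schemes.

For $n=1,2$ this gives a descent datum on $G_C$. Flat descent modulo all powers of $\pi$ produces $G\in\mathrm{Gr}_O$ with $G\otimes O_C=G_C$.

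The identity of $G_C$ corresponds to a map $\underline G_C^O\to\mathcal G$. By construction of the descent datum, it descends along the epimorphism $\underline G_C^O\to\underline G$. On $\mathcal B_{\mathbb A}$, the resulting map $\underline G\to\mathcal G$ is the projection onto $G_C^\natural$. So it is a homomorphism and induces $G^\natural\simeq\mathcal G$. $\square$

## 7. Applications

### 7.1. Close valuation rings

*Proof of Theorem B.* Identify the residue fields by the given isomorphism, and write $O'=\mathfrak S/d'$. Since $k$ is perfect, the isomorphism is $W(k)$-linear, and hence $\mathfrak S$-linear. Thus $(d,u^N)=(d',u^N)$.

By the Theorem, both categories are equivalent to the category of Kisin groups that are $s$-bounded for every $s$ in this ideal. On both sides, the group of geometric points is $\mathcal G(\mathbb A)$.

Both categories are closed under flat closed subgroups and quotients. In each, the categorical kernel is the closure of the generic kernel. So a sequence is short exact if and only if its first arrow is the kernel of the second and the second is the cokernel of the first. Any equivalence preserves this condition. $\square$

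### 7.2. Group schemes of period $p$

*Proof of Theorem A.* Apply Theorem B to $O/p\simeq k[[u]]/u^e$. Having period $p$ can be tested on geometric generic points, so the equivalence preserves it. The $p$-th power map of $G$ induces multiplication by $p$ on $\omega_G$. So period $p$ implies $p\,\omega_G=0$. $\square$

*Remark.* The bound is exact: by the Theorem, $G^\natural$ comes from $O'=\mathfrak S/d'$ if and only if $d'\omega_G=0$. For example, $\mu_{p^2}$ over $O$ has no partner over $k[[u]]$, and the group $y^p=u^{e+1}y$ has no partner over $O$.

### 7.3. Modules and Lie algebras

For a $\psi$-module $L$, put
$$\mathcal G_L=\ker(\psi-\varphi:L\otimes\mathcal O\to\varphi^*L\otimes\mathcal O),\qquad \varphi(l\otimes b)=(1\otimes l)\otimes\varphi(b).$$
The quotients $L[p^{i+1}]/L[p^i]$ are free over $S$, and étale $\varphi$-modules over $F$ are trivial. So $L\otimes\mathbb A$ has a $\psi$-stable filtration with quotients $(O_F,\psi=a)$.

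By (2.1.1), $\psi-\varphi$ is an epimorphism, and $\mathcal G_L$ is of type $p$ over $\mathbb A$. As in 3.2.1 a),
$$\operatorname{Def}_{\mathcal G_L}(\tilde B,I)=\operatorname{coker}\psi\otimes I.$$
Thus $\mathcal G_L$ is $d$-bounded if and only if $d\cdot\operatorname{coker}\psi=0$.

Put $\mathcal O_\infty=\mathcal O[1/p]/\mathcal O$.

**Lemma 7.3.1.** *Over $B\in\mathcal B_{\mathbb A}$, the group $\operatorname{Hom}(\mathcal A_a,\mathcal O_\infty)$ is free over $B/p$ on the map $y\mapsto y/p$, and $\operatorname{Ext}^1(\mathcal A_a,\mathcal O_\infty)=0$.*

*Proof.* Write $\mathcal A_a=T_\alpha/p$ with $\alpha$ Teichmüller. By 2.1.2, the cochain complex of $T_\alpha$ with values in $\mathcal O/p^r$ is the completed tensor product of $B/p^r$ with the cobar complex of the coalgebra $\bigoplus\mathbb Ze_n$.

This coalgebra is the graded dual of $\mathbb Z[X]$. So its cobar complex is homotopy equivalent to $\mathbb Z\oplus\mathbb Ze_1[-1]$. Since $\mathcal O_\infty$ is acyclic, we obtain
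$$\operatorname{Hom}(T_\alpha,\mathcal O_\infty)=(B[1/p]/B)\,t,\qquad\operatorname{Ext}^1(T_\alpha,\mathcal O_\infty)=0.$$
Now use $0\to T_\alpha\xrightarrow{p}T_\alpha\to\mathcal A_a\to0$. $\square$

The multilinear part of the next proposition has an analogue in classical Dieudonné theory [He].

**Proposition 7.3.2.** *a) Every commutative Kisin group $\mathcal G$ that is of type $p$ over $\mathbb A$ is isomorphic to some $\mathcal G_L$.*

*b) Multi-additive maps $\prod\mathcal G_{L_i}\to\mathcal G_{L'}$ correspond bijectively to $\mathfrak S$-multilinear maps $\prod L_i\to L'$ compatible with $\psi$.*

*Proof.* Write $L^\vee=\operatorname{Hom}(L,\mathfrak S[1/p]/\mathfrak S)$. This is an exact duality on finite $p$-power torsion $\mathfrak S$-modules without $u$-torsion, because they are successive extensions of copies of $S$.

a) Put $\mathcal M=\mathcal Hom(\mathcal G,\mathcal O_\infty)$. By 7.3.1, for $B\in\mathcal B_{\mathbb A}$ the module $\mathcal M(B)$ is a successive extension of copies of $B/p$, and its formation commutes with base change. Descending modulo all $\mathfrak m^n$ gives $\mathcal M=M\otimes\mathcal O$, with $M$ finite, killed by a power of $p$, and without $u$-torsion.

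The Frobenius of $\mathcal O_\infty$ induces a map $\varphi^*M\to M$. On the graded piece belonging to $\mathcal A_a$ it is multiplication by $a$. So $L=M^\vee$, with the transposed map, is a $\psi$-module. The evaluation map $\mathcal G\to\mathcal G_L$ is an isomorphism on graded pieces over $\mathbb A$, and hence an isomorphism.

b) The same argument on graded pieces gives $\mathcal Hom(\mathcal G_L,\mathcal O_\infty)=L^\vee\otimes\mathcal O$ for every $\psi$-module $L$. Let $L'$ be any finite $p$-power torsion module without $u$-torsion. Dualising a presentation of $L'^\vee$ exhibits $L'\otimes\mathcal O$ as the kernel of a linear map between finite powers of $\mathcal O_\infty$. Therefore
$$\mathcal Hom(\mathcal G_L,L'\otimes\mathcal O)=\operatorname{Hom}_{\mathfrak S}(L,L')\otimes\mathcal O.$$
The module $\operatorname{Hom}_{\mathfrak S}(L,L')$ is of the same kind as $L'$, so this formula can be iterated. It shows that every multi-additive map $\prod\mathcal G_{L_i}\to L'\otimes\mathcal O$ is the restriction of a unique multilinear map $\beta$.

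On $\prod\mathcal G_{L_i}$ we have $\varphi\beta(x_1,\dots,x_n)=(\varphi^*\beta)(\psi x_1,\dots,\psi x_n)$. By uniqueness, $\beta$ takes values in $\mathcal G_{L'}$ exactly when $\psi\beta=(\varphi^*\beta)(\psi,\dots,\psi)$. $\square$

*Proof of Theorem C.* Lazard's correspondence [Lz] identifies groups of $p$-power exponent and class $<p$ with Lie rings of $p$-power exponent and class $<p$. It is functorial and preserves the underlying set.

Apply it to functors of points. Our group schemes become commutative $p$-group schemes in $\mathrm{Gr}_O$ equipped with a bi-additive Lie bracket of class $<p$.

By the Theorem, (6.3.1) and 7.3.2, such commutative group schemes are equivalent to $\psi$-modules with $d\cdot\operatorname{coker}\psi=0$. This equivalence is compatible with multilinear maps and their composition. Antisymmetry, the Jacobi identity and the bound on the class are multilinear identities, so they are preserved in both directions. Finally, for odd $p$ an antisymmetric bracket is alternating, and for $p=2$ the bracket is zero. $\square$
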